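\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Sec}{\mathcal{S}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}{\mathbf{1}}
\newcommand{\ZD}{\operatorname{ZD}}
\newcommand{\Gf}{\Gamma^{\mathrm{free}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{mydef}{Definition}[section]
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{prop}[mydef]{Proposition}
\newtheorem{rk}[mydef]{Remark}

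\title{Zero-dispersion limit for the intermediate long wave equation with arbitrary $L^2$ initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the intermediate long wave equation with small dispersion, on the torus and on the line. We prove that for every real initial data in $L^2$, the solutions have a weak limit as the dispersion vanishes, uniformly on compact time intervals. The limit is characterized by a problem of thin obstacle type in a half-plane of the spectral variable. For bounded $C^3$ data under a mild condition on the critical points, it is given by the harmonic measure of finitely many bands, which evolve according to Whitham equations. When the depth tends to infinity, the limit becomes the signed sum of branches of the multivalued Burgers solution, as found for the Benjamin-Ono equation by Miller and Xu and by Gassot. The proof does not use inverse scattering. It rests on a Weyl theory for the nonlocal Lax operator, with estimates that hold for large potentials.
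\end{abstract}

\tableofcontents

\section{Introduction}

This paper is devoted to the limit $\eps\to0$ in the intermediate long wave equation
\begin{equation}\tag{ILW-$\eps$}\label{eq:ilw}
\partial_tu=\partial_x\big(K_\delta(\eps D)u-u^2\big),\qquad K_\delta(k)=k\coth(\delta k)-\frac1\delta,\qquad D=-i\partial_x .
\end{equation}
The unknown is real valued, and $x$ belongs to $\X$, which is either $\R$ or $\T=\R/2\pi\mathbb Z$. Functions on $\T$ are viewed as periodic functions on $\R$.

This equation models internal waves in a stratified fluid of finite depth, measured by $\delta>0$ \cite{Joseph,KKD}. It becomes the Benjamin-Ono equation when $\delta\to\infty$ and, after rescaling, the KdV equation when $\delta\to0$. It is globally well-posed in $L^2(\X)$: solutions belong to $C(\R,L^2)$, depend continuously on the data and conserve the $L^2$ norm \cite{CLOP}. Data in $H^\infty$ give solutions in $H^\infty$ \cite{ABFS}. Setting $\eps=0$ gives the inviscid Burgers equation. Once the Burgers solution has broken, one expects oscillations of amplitude $1$ and wavelength $\eps$. The question is whether they have a weak limit, and what this limit is.

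\subsection{Zero-dispersion limit}

For the Benjamin-Ono equation, the answer was found by Miller and Xu on the line \cite{MillerXu} and by Gassot on the torus \cite{Gassot1}. The weak limit is the alternating sum of the solutions $v$ to $v=u_0(x-2tv)$. In a form which makes sense for all bounded data \cite{Maehlen}, it reads
\begin{equation}\label{eq:alt}
u^B_{alt}(t,x)=\int_\R\big(\un_{v>0}-\un_{v>u_0(x-2tv)}\big)\dd v .
\end{equation}
We solve the problem at finite depth, with no assumption on the shape, the sign, the size or the smoothness of the data.

\begin{thm}[Zero-dispersion limit for the intermediate long wave equation]\label{thm:main}
Let $\delta>0$ and let $u_0\in L^2(\X)$ be real valued. There exists a weakly continuous map $t\in\R\mapsto\ZD_\delta[u_0](t)\in L^2(\X)$ with the following property. Let $u_0^\eps$ be real data such that $u_0^\eps\to u_0$ in $L^2(\X)$, for instance $u_0^\eps=u_0$, and let $u^\eps$ be the solution to~\eqref{eq:ilw} with initial data $u_0^\eps$. Then, uniformly on compact time intervals,
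\[
u^\eps(t)\rightharpoonup\ZD_\delta[u_0](t)\quad\text{weakly in }L^2(\X)\text{ as }\eps\to0 .
\]
\end{thm}

The limit is identified in Theorems~\ref{thm:char} and~\ref{thm:whitham} below. This identification also explains formula~\eqref{eq:alt} as a degenerate case.

\begin{thm}[Deep water limit]\label{thm:deep}
Let $u_0\in L^2\cap L^\infty(\X)$ be real valued. For every $t\in\R$, $\ZD_\delta[u_0](t)$ converges weakly in $L^2(\X)$ to $u^B_{alt}(t)$ as $\delta\to\infty$.
\end{thm}

\paragraph{Zero-dispersion limit for the intermediate long wave equation}
A Lax pair and a formal inverse scattering transform are due to Kodama, Ablowitz and Satsuma \cite{KAS}, and a formal Weyl law to Minzoni and Miloh \cite{MM}. The closest earlier work is that of Mitchell \cite{Mitchell}. It concerns positive decaying data on the line with a single lobe, which are replaced by multisolitons built from a formal WKB analysis. Mitchell expresses the distributional limit of these multisolitons through an equilibrium measure, and proves their $L^2$ convergence to the Burgers solution from $t=0$ up to the breaking time. To our knowledge, no result was available after the breaking time for the solution with data $u_0$ itself, for data with several lobes or changing sign, or on the torus. Since these multisolitons converge to $u_0$ at $t=0$, Theorem~\ref{thm:main} shows in particular that they have the same weak limit as the true solution at all times.

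\paragraph{Zero-dispersion limit for the Benjamin-Ono equation}
The results in \cite{MillerXu,Gassot1} are stated for suitable approximations of data with one bump, and for the cosine; see \cite{Gassot2} for the removal of this approximation on the torus. G\'erard's explicit formula for the solution \cite{Gerard1} then gave the weak limit for general bounded data on the line \cite{Gerard2,Chen} and on the torus \cite{Maehlen}. It also gave the oscillations for rational data \cite{BGGM}, and it has been extended to the hierarchy \cite{GerardHe}. We do not know of any such formula at finite depth.

\paragraph{Zero-dispersion limit for the KdV equation}
Lax and Levermore \cite{LL} described the weak limit for approximate single well data by a variational problem. Venakides considered periodic data \cite{Venakides}, and the oscillations were computed by Deift, Venakides and Zhou \cite{DVZ}. The multiphase modulation equations are due to Flaschka, Forest and McLaughlin \cite{FFM}. Theorems~\ref{thm:char} and~\ref{thm:whitham} provide counterparts of the variational conditions of \cite{LL} and of the equations of \cite{FFM}.

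\subsection{Description of the limit}

If $u$ solves~\eqref{eq:ilw}, then $2\delta u(2\delta t,x)$ solves the same equation with parameters $(1/2,2\delta\eps)$ in place of $(\delta,\eps)$. From now on we therefore take $\delta=1/2$, we write $K=K_{1/2}$ and $\ZD=\ZD_{1/2}$, and we recover the general case through
\begin{equation}\label{eq:scaling}
\ZD_\delta[u_0](t)=N^{-1}\ZD[Nu_0](t/N),\qquad N=2\delta .
\end{equation}

The spectral variable is denoted by $\lambda$, and \emph{we always write $\eta=\Im\lambda$}. For $0<\alpha<1$, we set
\[
\HH=\{\lambda\in\C\mid\eta<\pi\},\qquad \Sec_\alpha=\{\lambda\in\C\mid |\lambda|\geq1,\ \eta\leq-\alpha|\lambda|\}.
\]
The function $a(\xi)=\xi+e^{-\xi}-1$ maps the strip $0<\Im\xi<\pi$ conformally onto $\HH\setminus[0,\infty)$. We denote its inverse by $\xi(\lambda)$, and we define three continuous functions of $\lambda\in\overline\HH$:
\[
g(\lambda)=\Im\xi(\lambda),\qquad
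\Gamma_y(\lambda)=\int_0^yg(\lambda+u_0(z))\dd z,\qquad
\Gf(t,x,\lambda)=\Im\big(x\xi(\lambda)-t(\xi(\lambda)-\lambda)^2\big).
\]
The initial data enter the problem only through the family $(\Gamma_y)_{y\in\R}$.

\begin{mydef}[Admissible exponent]\label{def:adm}
A continuous function $\Gamma:\overline\HH\to\R$ is an admissible exponent at $(t,x)\in\R^2$ if the following holds.
\begin{enumerate}
\item (Boundary condition) $\Gamma$ is harmonic in $\HH\setminus\R$ and equal to $\pi x$ on $\partial\HH$.
\item (Comparison with the data) For every $y\in\R$, $|\Gamma-\Gamma_y|$ is subharmonic in $\HH$.
\item (Behavior at infinity) $\Gamma$ has at most polynomial growth, and $\Gamma-\Gf(t,x,\cdot)$ is bounded on every sector $\Sec_\alpha$.
\end{enumerate}
\end{mydef}

\begin{thm}[Characterization of the limit]\label{thm:char}
Let $u_0\in L^2(\X)$ be real valued. At every $(t,x)\in\R^2$, there is exactly one admissible exponent $\Gamma(t,x,\cdot)$. For $x<x'$, one has
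\begin{equation}\label{eq:recover}
\int_x^{x'}\ZD[u_0](t)=\lim_{\kappa\to+\infty}\kappa\big[(x'-x)g(-i\kappa)-\Gamma(t,x',-i\kappa)+\Gamma(t,x,-i\kappa)\big].
\end{equation}
\end{thm}

For smoother data, the limit can be described by a multivalued solution. Let
\begin{equation}\label{eq:bands}
\Sigma=[\lambda_0,\lambda_1]\cup\dots\cup[\lambda_{2n-2},\lambda_{2n-1}]\cup[\lambda_{2n},\infty),\qquad\lambda_0<\dots<\lambda_{2n}.
\end{equation}
We denote by $g_\Sigma$ and $f_\Sigma$ the continuous functions on $\overline\HH$ which are harmonic in $\HH\setminus\Sigma$, vanish on $\Sigma$, and satisfy
\[
g_\Sigma=\pi\ \text{ and }\ f_\Sigma=0\ \text{ on }\partial\HH,\qquad g_\Sigma\ \text{ and }\ f_\Sigma+\Im\big((\xi(\lambda)-\lambda)^2\big)\ \text{ are bounded}.
\]
They are unique by the maximum principle. Thus $g_\Sigma/\pi$ is the harmonic measure of $\partial\HH$ in $\HH\setminus\Sigma$, and $g=g_{[0,\infty)}$.

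\begin{thm}[Multivalued solution and Whitham equations]\label{thm:whitham}
Let $u_0\in L^2(\X)$ be real valued.
\begin{enumerate}
\item (Characteristics) For $(t,x,\lambda)\in\R^3$, there is a unique real number $Y=Y(t,x,\lambda)$ such that, for every $y\neq Y$, the function $(Y-y)(\Gamma(t,x,\cdot)-\Gamma_y)$ is subharmonic near $\lambda$ and nonnegative on $\R$ near $\lambda$. The function $Y$ is continuous, and $x\mapsto Y(t,x,\lambda)$ is an increasing homeomorphism of $\R$, equal to the identity at $t=0$.
\end{enumerate}
Assume in addition that $u_0$ is bounded and $C^3$, and that the boundary of the set $\{u_0'=0\}$ is at most countable.
\begin{enumerate}\setcounter{enumi}{1}
\item (Branches) For every $t$ and almost every $x$, the equation
\begin{equation}\label{eq:branches}
v=u_0(Y(t,x,-v))
\end{equation}
has finitely many solutions. The closure $\Sigma(t,x)$ of $\{\lambda\in\R\mid\lambda+u_0(Y(t,x,\lambda))>0\}$ is then of the form~\eqref{eq:bands}, where the numbers $-\lambda_j$ solve~\eqref{eq:branches}, and
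\begin{equation}\label{eq:formula}
\ZD[u_0](t,x)=\frac1\pi\int_\R\big(g(\lambda)-g_{\Sigma(t,x)}(\lambda)\big)\dd\lambda .
\end{equation}
\item (Whitham equations) For every $\lambda\in\HH\setminus\R$, in the sense of distributions on $\R^2$,
\begin{equation}\label{eq:whitham}
\partial_t\,g_{\Sigma(t,x)}(\lambda)=\partial_x\,f_{\Sigma(t,x)}(\lambda).
\end{equation}
\end{enumerate}
\end{thm}

\begin{rk}[Comparison with the signed sum of branches]
If one replaces $g/\pi$ and $g_\Sigma/\pi$ in~\eqref{eq:formula} by the indicator functions of $(-\infty,0)$ and $\R\setminus\Sigma$, one gets the alternating sum of the branches $-\lambda_j$. Finite depth thus has two effects: the indicator function of the gaps becomes a harmonic measure, and the straight characteristics $x-2tv$ become $Y(t,x,-v)$. The additional assumption in Theorem~\ref{thm:whitham} holds for the single well data of \cite{Gassot1} and for all analytic data on $\T$. We do not describe the profile of the oscillations at scale $\eps$.
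\end{rk}

\subsection{Strategy of proof}

After rescaling, the Lax operator is $L=a(D)-q$, where $q(t,x)=u^\eps(\eps t,\eps x)$. This self-adjoint form of the spectral problem of \cite{KAS} is used by Harrop-Griffiths, Killip and Vi\c san in \cite{HKV}. The equation $L\psi=\lambda\psi$ relates $\psi(x)$ to $\psi(x+i)$ and has infinitely many independent solutions, so that there is no transfer matrix at first sight.

Our starting point is that $e^{\pm\pi x}Le^{\mp\pi x}$ is again self-adjoint, up to the constant $\pm i\pi$, for every real potential. This gives three resolvents whose bounds do not depend on $q$. Their differences single out a plane of solutions, holomorphic in the strip $|\eta|<\pi$, and a line of Weyl solutions, holomorphic in $\HH\setminus\R$. We measure a Weyl solution with the $i$-periodic weight $(1+e^{-2\pi x})^{-1}$. Its commutator with $e^{-D}$ has rank one, as in Kato's examples of positive commutators \cite{Kato2}. This yields exact formulas for the derivatives in $t$ and $x$ of the weighted norm, which we write $e^{-\Gamma^\eps/\eps}$. Conservation of the $L^2$ norm is then enough to make the family $\Gamma^\eps$ compact.

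Next we transport the plane of solutions between two points of space-time. The logarithm of the norm of this transfer operator is subharmonic in $\lambda$, also across the spectrum. This principle goes back to Herman \cite{Herman} and to Craig and Simon \cite{CS}. In the limit, it gives the second condition in Definition~\ref{def:adm}. This condition plays the part of Kruzhkov's entropy inequalities \cite{Kruzhkov}, with the functions $\Gamma_y$ in place of the constants, and it implies uniqueness. A related description by integrated densities is used in generalized hydrodynamics \cite{HD}.

\subsection{Plan of the paper}

Section~\ref{sec:weyl} develops the Weyl theory of the Lax operator. In section~\ref{sec:limit}, we pass to the limit and prove Theorems~\ref{thm:main} and~\ref{thm:char}. In section~\ref{sec:structure}, we study the limit problem and prove Theorems~\ref{thm:deep} and~\ref{thm:whitham}.

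\section{Weyl solutions for the Lax operator}\label{sec:weyl}

In this section, $q$ is a smooth real function on $\R$, bounded together with all its derivatives. The constants do not depend on $q$.

Let us first record the properties of $a$ that we need. On the strip $0<\Im\xi<\pi$ one has $\Im a'>0$, so $a$ is injective there. If $\beta=\Im\xi$, then $\Im a(\xi)=\beta-e^{-\Re\xi}\sin\beta<\beta$. When this quantity vanishes, $a(\xi)=\beta\cot\beta-1-\log(\beta/\sin\beta)$, which decreases from $0$ to $-\infty$ as $\beta$ goes from $0$ to $\pi$. Since $a$ is proper on the closed strip and sends its two sides onto $[0,\infty)$ and $\partial\HH$, the image of the strip is $\HH\setminus[0,\infty)$. It also follows that $\max(\eta,0)\leq g\leq\pi$, and that $g$ is nonincreasing on $\R$, with $g(-\infty)=\pi$ and $g=0$ on $[0,\infty)$. Finally $e^{-\xi}=\lambda+1-\xi$, and $\Re\xi<0$ when $\eta<0$, so that
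\begin{equation}\label{eq:xi}
|\xi(\lambda)|\leq C(1+|\lambda|)\ \text{ in }\HH,\qquad|\xi(\lambda)|\leq C\log(2+|\lambda|)\ \text{ if }\eta<0 .
\end{equation}
Hence on $\Sec_\alpha$, one has $e^{-\xi(\lambda)}\sim\lambda$ at infinity, $\xi'(\lambda)=O(1/|\lambda|)$, and $g$ stays in a compact subset of $(0,\pi)$.

\subsection{Three resolvents}

Let $\DD$ be the space of $f\in L^2(\R)$ such that $(|k|+e^{-k})\widehat f\in L^2$. By the Paley-Wiener theorem, these are the functions in $H^1(\R)$ which extend to the Hardy space of the strip $0<\Im z<1$, and $e^{-D}f=f(\cdot+i)$. This space is stable under multiplication by holomorphic functions which are bounded on the strip together with their derivative. For $\theta\in\{-\pi,0,\pi\}$, we set
\[
\DD_\theta=e^{-\theta z}\DD,\qquad X_\theta=e^{-\theta x}L^2(\R).
\]
A partition of unity made of primitives of $e^{-z^2}$ shows that $\DD_0\subset\DD_\pi+\DD_{-\pi}$. On this last space, we define
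\[
L\psi=D\psi+\psi(\cdot+i)-(1+q)\psi .
\]
One has $e^{\theta x}Le^{-\theta x}=D+\cos(\theta)e^{-D}-1-q+i\theta$, and the operators $D\pm e^{-D}-1-q$ are self-adjoint with domain $\DD$. Therefore, when $\eta\neq\theta$, the operator $L-\lambda:\DD_\theta\to X_\theta$ has an inverse $G_\theta=G_\theta(\lambda)$, holomorphic in $\lambda$, and
\begin{equation}\label{eq:resolvent}
\|e^{\theta x}G_\theta f\|_{L^2}\leq|\eta-\theta|^{-1}\|e^{\theta x}f\|_{L^2}.
\end{equation}
We denote by $W_+(\lambda)$, $W_-(\lambda)$ and $W(\lambda)$ the kernels of $L-\lambda$ in $\DD_\pi+\DD_0$, $\DD_0+\DD_{-\pi}$ and $\DD_\pi+\DD_{-\pi}$ respectively.

\begin{lem}[Weyl solutions]\label{lem:dim}
If $\lambda\in\HH\setminus\R$, then $\dim W_+(\lambda)=\dim W_-(\bar\lambda)=1$. If $|\eta|<\pi$, then $\dim W(\lambda)=2$. In these cases, $W_+$, $W_-$ and $W$ are the images of $C_c^\infty(\R)$ under $G_\pi-G_0$, $G_0-G_{-\pi}$ and $G_\pi-G_{-\pi}$ respectively.
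\end{lem}

\begin{proof}
Let $\theta>\theta'$ and $\eta\notin\{\theta,\theta'\}$. The operator $L-\lambda:\DD_\theta+\DD_{\theta'}\to X_\theta+X_{\theta'}$ is bounded and onto. If $\psi_1\in\DD_\theta$, $\psi_2\in\DD_{\theta'}$ and $\psi_1-\psi_2$ is in its kernel, then $(L-\lambda)\psi_1=(L-\lambda)\psi_2$ belongs to $X_\theta\cap X_{\theta'}$. The kernel is thus $(G_\theta-G_{\theta'})(X_\theta\cap X_{\theta'})$.

Along a norm-continuous path of surjective operators, the dimension of the kernel is constant, since it is the index of a semi-Fredholm operator \cite[Theorem IV.5.17]{Kato1}. We may therefore assume that $q=0$ and $\lambda\notin\R$. In this case,
\[
G_\theta f(x)=\frac1{2\pi}\int_{\Im k=\theta}\frac{e^{ikx}\widehat f(k)}{a(k)-\lambda}\dd k .
\]
By the residue theorem, the kernel is spanned by the functions $e^{ikx}$, where $k$ is a root of $a(k)=\lambda$ with $\theta'<\Im k<\theta$. There is one simple root $\xi(\lambda)$ in $0<\Im k<\pi$ when $\eta<\pi$. By conjugation, there is one in $-\pi<\Im k<0$ when $\eta>-\pi$. This gives the dimensions. The last claim follows by density.
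\end{proof}

If $f\in C_c^\infty$, all the derivatives of $G_\theta f$ belong to $\DD_\theta$, as one sees by commuting $G_\theta$ with translations. Hence the elements of $W_\pm$ and $W$ can be differentiated without leaving the corresponding sum of spaces $\DD_\theta$.

\subsection{Green formula}

Let $\sigma(z)=(1+e^{-2\pi z})^{-1}$ and $\sigma_x=\sigma(\cdot-x)$. The function $\sigma$ is $i$-periodic. Its only pole in the strip $0\leq\Im z\leq1$ is $i/2$, with residue $1/2\pi$. On $\R$, the derivative $\sigma'=2\pi\sigma(1-\sigma)$ is comparable to $e^{-2\pi|\cdot|}$ and has integral $1$. We write
\[
\psi^c(x)=\psi(x+i/2),\qquad\|\psi\|_x^2=\int_\R\sigma_x'|\psi|^2,\qquad J_x(\psi,\varphi)=\int_\R\sigma_x'\psi\bar\varphi-\psi^c(x)\overline{\varphi^c(x)} .
\]

\begin{lem}[Green formula]
Let $\psi\in\DD_\theta$ and $\varphi\in\DD_{\theta'}$. Then
\begin{equation}\label{eq:green}
\int_\R w\,\big(L\psi\,\bar\varphi-\psi\,\overline{L\varphi}\big)=iJ_x(\psi,\varphi)
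\end{equation}
holds with $w=\sigma_x$ if $\theta+\theta'\geq0$, and with $w=\sigma_x-1$ if $\theta+\theta'\leq0$. For all $\psi,\varphi\in\DD_\pi+\DD_{-\pi}$,
\begin{equation}\label{eq:green2}
\partial_xJ_x(\psi,\varphi)=i\int_\R\sigma_x'\,\big(L\psi\,\bar\varphi-\psi\,\overline{L\varphi}\big).
\end{equation}
\end{lem}

\begin{proof}
In both cases, $w(z)e^{-(\theta+\theta')z}$ and its derivative are bounded in the strip away from the pole, which justifies the following computations. The potential does not contribute. The term $D$ gives $-i\int w(\psi\bar\varphi)'=i\int\sigma_x'\psi\bar\varphi$. The shift gives the integral of the meromorphic function $w(z)\psi(z)\overline{\varphi(\bar z+i)}$ over $\R+i$, minus its integral over $\R$. By the residue theorem, this is $-i\psi^c(x)\overline{\varphi^c(x)}$. Differentiating~\eqref{eq:green} in $x$ gives~\eqref{eq:green2} for each pair $(\theta,\theta')$, hence in general.
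\end{proof}

For a nonzero $\psi\in W_+(\lambda)$, we define
\[
F(x)=\int_\R\sigma_x|\psi|^2 .
\]
Formula~\eqref{eq:green} with $\varphi=\psi$, together with $0<\sigma'\leq2\pi\sigma$, gives
\begin{equation}\label{eq:Fx}
0<-\partial_xF=\|\psi\|_x^2=2\eta F+|\psi^c|^2\leq2\pi F .
\end{equation}

\begin{lem}[Local bounds and duality]\label{lem:local}
Let $\lambda\in\HH\setminus\R$, let $\psi\in W_+(\lambda)$ and $\varphi\in W_-(\bar\lambda)$ be nonzero, and set $\Lambda=1+|\lambda|+\|q\|_x$. Then
\begin{equation}\label{eq:cauchy}
|\psi^c(x)|+|D\psi^c(x)|\leq C\Lambda\|\psi\|_x,\qquad|\eta|F(x)\leq C\Lambda^2\|\psi\|_x^2 .
\end{equation}
The number $J=J_x(\psi,\varphi)$ is nonzero and independent of $x$. For $f\in X_\pi\cap X_{-\pi}$,
\begin{equation}\label{eq:rankone}
(G_\pi-G_0)(\lambda)f=\frac{\psi}{iJ}\int_\R f\bar\varphi,\qquad(G_0-G_{-\pi})(\bar\lambda)f=\frac{\varphi}{i\bar J}\int_\R f\bar\psi .
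\end{equation}
Finally,
\begin{equation}\label{eq:dual}
\frac1{C\Lambda^2}\leq\frac{\|\psi\|_x\|\varphi\|_x}{|J|}\leq\frac C{|\eta|}+\frac C{\pi-\eta}.
\end{equation}
\end{lem}

\begin{proof}
Let $z_0=x+i/2$. We apply the Cauchy formula to $\psi(z)e^{-(z-z_0)^2}$ on the strip. On the upper side, we substitute $\psi(\cdot+i)=(\lambda+1+q-D)\psi$ and integrate by parts. This bounds $|\psi(z_0)|+|\psi'(z_0)|$ by $C\int\sigma_x'(1+|\lambda|+|q|)|\psi|$, which proves the first inequality in~\eqref{eq:cauchy}. The same holds for $\varphi$. The second inequality then follows from~\eqref{eq:Fx}.

By~\eqref{eq:green2}, $J$ does not depend on $x$. We apply~\eqref{eq:green} to $(G_\pi f,\varphi)$ with $w=\sigma_x$, and to $(G_0f,\varphi)$ with $w=\sigma_x-1$. The difference reads
\[
\int_\R f\bar\varphi=iJ_x\big((G_\pi-G_0)f,\varphi\big).
\]
Since $(G_\pi-G_0)f$ is a multiple of $\psi$, we get $J\neq0$ and the first formula in~\eqref{eq:rankone}. The second one is obtained in the same way from the pairs $(G_0(\bar\lambda)f,\psi)$ and $(G_{-\pi}(\bar\lambda)f,\psi)$.

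The lower bound in~\eqref{eq:dual} follows from the pointwise bounds on $\psi^c$ and $\varphi^c$. For the upper bound, we take $f=\sigma_x'\varphi$. Then $\|e^{\theta(\cdot-x)}f\|_{L^2}\leq C\|\varphi\|_x$, so that $\|G_\theta f\|_x\leq C|\eta-\theta|^{-1}\|\varphi\|_x$ by~\eqref{eq:resolvent}. On the other hand, $\|(G_\pi-G_0)f\|_x=\|\psi\|_x\|\varphi\|_x^2/|J|$ by~\eqref{eq:rankone}.
\end{proof}

\begin{lem}[Large spectral parameter]\label{lem:large}
Let $0<\alpha<1$. There is $c>0$ such that the following holds with $Q(x)^2=\int e^{-c|y-x|}q(y)^2\dd y$. If $\lambda\in\Sec_\alpha$, $\xi=\xi(\lambda)$ and $\psi\in W_+(\lambda)\setminus\{0\}$, then $\psi^c$ does not vanish, and
\begin{equation}\label{eq:large}
-\frac{\partial_xF}{2F}=\Im\xi+O\Big(\frac Q{|\lambda|}\Big),\qquad
\frac{D\psi^c}{\psi^c}=\xi-e^{\xi}\int_\R\sigma_x'q+O\Big(\frac{1+Q^2}{|\lambda|^2}\Big).
\end{equation}
The constants only depend on $\alpha$.
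\end{lem}

\begin{proof}
Since $\eta<0$, \eqref{eq:Fx} gives $|\psi^c|^2\geq2|\eta|F>0$. We may assume that $x=0$ and $\psi(i/2)=\psi_0(i/2)$, where $\psi_0(z)=e^{i\xi z}$. As $\Im\xi$ stays in a compact subset of $(0,\pi)$, there is $c>0$ such that $\sigma'/2\pi\leq\sigma|\psi_0|^2\leq e^{-c|\cdot|}$ on $\R$.

The function $r=\psi-\psi_0\in\DD_\pi+\DD_0$ satisfies $(L-\lambda)r=q\psi_0$ and $r^c(0)=0$. Formula~\eqref{eq:green} for the pair $(r,r)$ reads
\[
2|\eta|\int\sigma|r|^2+\int\sigma'|r|^2=2\Im\int\sigma q\psi_0\bar r,\qquad\text{so that}\qquad\int\sigma|r|^2\leq\frac{Q^2}{\eta^2}.
\]
The quantity $-\partial_xF/2F$ is the Rayleigh quotient at $\psi$ of the multiplication by $\pi(1-\sigma)$ in $L^2(\sigma\dd y)$. The value of this quotient at $\psi_0$ is $\Im\xi$, and the first estimate follows.

Next, $m=\psi/\psi_0$ satisfies $m(i/2)=1$, $\int\sigma'|m-1|^2\leq2\pi Q^2/\eta^2$, and
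\[
Dm+e^{-\xi}\big(m(\cdot+i)-m\big)=qm .
\]
We integrate this equation against $\sigma'$. The residue theorem gives $\int\sigma'(m(\cdot+i)-m)=-Dm(i/2)$, hence
\[
e^{-\xi}Dm(i/2)=-\int\sigma'q-\int\sigma'q\,(m-1)+i\int\sigma''(m-1).
\]
Since $|\sigma''|\leq2\pi\sigma'$ and $D\psi^c(0)/\psi^c(0)=\xi+Dm(i/2)$, this is the second estimate.
\end{proof}

\subsection{Time evolution}

Now let $q$ be a solution to $\partial_tq=\partial_x(K(D)q-q^2)$, of class $H^\infty$ on the line or on a circle of any length. We set
\[
B(\lambda)=i\big(V-(D-\lambda)^2\big),\qquad V=\frac{2D}{1-e^{-D}}\,q=K(D)q+2q-iq' .
\]
The function $V$ is holomorphic in the strip $0<\Im z<1$, and bounded there with all its derivatives. Moreover $V(\cdot+i)-V=2iq'$, and $V^c=\frac D{\sinh(D/2)}q$ is real. From
\[
[L,V]=-iV'+2iq'e^{-D},\qquad[L,(D-\lambda)^2]=-q''-2iq'(D-\lambda),
\]
we obtain the Lax identity
\begin{equation}\label{eq:lax}
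[L,B(\lambda)]=V'+iq''-2q'(L-\lambda+1+q)=\partial_tq-2q'(L-\lambda).
\end{equation}

\begin{lem}[Evolution of the Weyl solutions]\label{lem:time}
For each of the three families of spaces in Lemma~\ref{lem:dim}, the equation $\partial_t\psi=B(\lambda)\psi$ defines an isomorphism $U(t,s)$ from the space at time $s$ onto the space at time $t$, holomorphic in $\lambda$. These maps are compatible with the inclusions $W_\pm\subset W$. If $\lambda\in\HH\setminus\R$, and if $\psi\in W_+(\lambda)$ and $\varphi\in W_-(\bar\lambda)$ evolve in this way, then $J_x(\psi,\varphi)$ does not depend on $t$, and
\begin{equation}\label{eq:Ft}
\partial_tF=2\Re\big(\overline{\psi^c}\,(D-\lambda)\psi^c\big).
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:dim}, each space has, locally in $(t,\lambda)$, a basis $e_j=(G_\theta-G_{\theta'})f_j$ with fixed $f_j\in C_c^\infty$. This basis and its $x$-derivatives are smooth in $t$ and holomorphic in $\lambda$. Differentiating $(L-\lambda)e_j=0$ gives $(L-\lambda)\partial_te_j=(\partial_tq)e_j$, while \eqref{eq:lax} gives $(L-\lambda)Be_j=(\partial_tq)e_j$. Hence $Be_j-\partial_te_j$ lies in the span of the basis. The equation $\partial_t\psi=B\psi$ is thus a linear differential system for the coordinates of $\psi$, with coefficients holomorphic in $\lambda$. This defines $U$, and compatibility follows from uniqueness.

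Let $\psi$ and $\varphi$ evolve with spectral parameters $\lambda$ and $\mu$, and set $\psi_1=(D-\lambda)\psi$, $\varphi_1=(D-\mu)\varphi$. Then $(L-\lambda)\psi_1=-iq'\psi$ and $(L-\mu)\varphi_1=-iq'\varphi$. Since $\Re(iV)=q'$ on $\R$, one has
\begin{equation}\label{eq:cont}
\partial_t(\psi\bar\varphi)=2q'\psi\bar\varphi-\big(\partial_x-i(\lambda-\bar\mu)\big)(\psi_1\bar\varphi+\psi\bar\varphi_1).
\end{equation}
Since $V^c$ is real, the same identity holds for $\psi^c\overline{\varphi^c}$ without the term containing $q'$.

When $\varphi=\psi$, we get $\partial_tF=2\Re\big(\int\sigma_xq'|\psi|^2+\int(\sigma_x'-2\eta\sigma_x)\psi_1\bar\psi\big)$. By~\eqref{eq:green} for the pair $(\psi_1,\psi)$, the sum of these two integrals is $\psi_1^c\overline{\psi^c}$. This is~\eqref{eq:Ft}. When $\mu=\bar\lambda$, we get
\[
\partial_tJ_x(\psi,\varphi)=2\int\sigma_x'q'\psi\bar\varphi-\partial_xJ_x(\psi_1,\varphi)-\partial_xJ_x(\psi,\varphi_1).
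\]
By~\eqref{eq:green2}, each of the last two derivatives equals $\int\sigma_x'q'\psi\bar\varphi$, so the right-hand side vanishes.
\end{proof}

\section{Convergence of the exponents}\label{sec:limit}

Let $u^\eps$ be as in Theorem~\ref{thm:main}, with $\eps\leq1/2$. By continuity of the flow at fixed $\eps$, there is an $H^\infty$ solution at distance at most $\eps$ from $u^\eps$ in $L^2$ for $|t|\leq1/\eps$. We may therefore assume that $u_0^\eps\in H^\infty(\X)$. From now on, the constants may depend on $\sup_\eps\|u_0^\eps\|_{L^2}$.

We apply section~\ref{sec:weyl} to $q(t,x)=u^\eps(\eps t,\eps x)$. For $\lambda\in\HH\setminus\R$, we let a nonzero $\psi\in W_+(\lambda)$ evolve as in Lemma~\ref{lem:time}, and we define
\[
\Gamma^\eps(t,x,\lambda)=-\frac\eps2\log\frac{F(t/\eps,x/\eps)}{F(0,0)} .
\]
This does not depend on the choice of $\psi$. We write $P=(t,x)$ and $P'=(s,y)$ for points of space-time.

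\subsection{Uniform bounds and initial data}

\begin{prop}[Bounds for the exponents]\label{prop:bounds}
For $\lambda\in\HH\setminus\R$, one has
\begin{gather}
\max(\eta,0)\leq\partial_x\Gamma^\eps\leq\pi,\label{eq:mono}\\
|\Gamma^\eps(P,\lambda)-\Gamma^\eps(P',\lambda)-\pi(x-y)|\leq C\sqrt{\pi-\eta}\,(1+|\lambda|)^2\big(|P-P'|^{1/2}+|P-P'|\big).\label{eq:holder}
\end{gather}
If $|t|,|x|,|x'|\leq R$, then
\begin{equation}\label{eq:sector}
|\Gamma^\eps(t,x,\lambda)-\Gf(t,x,\lambda)|\leq C(\alpha,R)\qquad\text{for }\lambda\in\Sec_\alpha,
\end{equation}
and for $\lambda=-i\kappa$ with $\kappa\geq1$,
\begin{equation}\label{eq:trace}
\Big|\Gamma^\eps(t,x',\lambda)-\Gamma^\eps(t,x,\lambda)-(x'-x)g(\lambda)+\Im\big(e^{\xi(\lambda)}\big)\int_x^{x'}u^\eps(t)\Big|\leq C(R)\big(\kappa^{-2}+\sqrt\eps\big).
\end{equation}
\end{prop}

\begin{proof}
Below, all the quantities from section~\ref{sec:weyl} are evaluated at $(t/\eps,x/\eps)$. Conservation of the $L^2$ norm gives, for every $t$ and every interval $I$ of length at most $1$,
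\begin{equation}\label{eq:L2}
\|q\|_{x/\eps}^2\leq\frac C\eps,\qquad\int_I\|q\|_{x/\eps}^2\dd x\leq C,\qquad\int_IQ^2\dd x\leq C(\alpha).
\end{equation}
By~\eqref{eq:Fx} and~\eqref{eq:Ft},
\begin{equation}\label{eq:derivatives}
\partial_x\Gamma^\eps=\eta+\frac{|\psi^c|^2}{2F}\in[0,\pi],\qquad\partial_t\Gamma^\eps=-\frac{\Re\big(\overline{\psi^c}(D-\lambda)\psi^c\big)}F .
\end{equation}
This proves~\eqref{eq:mono}, and shows that $|\psi^c|^2\leq2(\pi-\eta)F$. Together with~\eqref{eq:cauchy}, we deduce
\[
|\partial_x\Gamma^\eps-\pi|\leq C\sqrt{\pi-\eta},\qquad|\partial_t\Gamma^\eps|\leq C\sqrt{\pi-\eta}\,(1+|\lambda|)^2\big(1+\|q\|_{x/\eps}\big).
\]
Averaging $\Gamma^\eps(t,\cdot)-\Gamma^\eps(s,\cdot)$ over $[x,x+\ell]$, with $\ell=\min(1,|t-s|)$, gives~\eqref{eq:holder}.

When $\lambda\in\Sec_\alpha$, \eqref{eq:derivatives} and Lemma~\ref{lem:large} imply
\[
\partial_t\Gamma^\eps=-2\Re\Big(\frac{D\psi^c}{\psi^c}-\lambda\Big)(\partial_x\Gamma^\eps-\eta)=-2\Re(\xi-\lambda)\Im(\xi-\lambda)+O(1+Q^2).
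\]
The main term is $\partial_t\Gf$. Moreover $|\partial_x(\Gamma^\eps-\Gf)|\leq\pi$, and both functions vanish at $t=x=0$. Averaging over an interval of length $1$ gives~\eqref{eq:sector}.

Finally, let $\lambda=-i\kappa$. Then $2\kappa\leq|\psi^c|^2/F\leq2\kappa+2\pi$. Up to $O(\eps)$, the increment of $\Gamma^\eps$ between $x$ and $x'$ is therefore that of $-\eps\log|\psi^c|$, which is $\int_x^{x'}\Im(D\psi^c/\psi^c)$. We insert~\eqref{eq:large}. The function $x\mapsto\int\sigma'_{x/\eps}q$ is a mollification of $u^\eps(t)$ at scale $\eps$, so its integral over $[x,x']$ is $\int_x^{x'}u^\eps(t)+O(\sqrt\eps)$. This proves~\eqref{eq:trace}.
\end{proof}

\begin{lem}[Initial data]\label{lem:initial}
For $y\in\R$ and $\lambda\in\HH\setminus\R$, one has $\Gamma^\eps(0,y,\lambda)\to\Gamma_y(\lambda)$ as $\eps\to0$.
\end{lem}

\begin{proof}
Let $q_y^\eps(z)=u_0^\eps(y+\eps z)$. By continuity of translations in $L^2$, the function $y\mapsto\int\sigma'|q_y^\eps-u_0(y)|^2$ tends to $0$ in $L^1_{loc}$. From any sequence $\eps\to0$, we extract a subsequence along which it tends to $0$ almost everywhere. We fix such a point $y$ and set $v=u_0(y)$.

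If $f$ is a polynomial times $e^{-z^2}$, then $q_y^\eps f\to vf$ in $L^2$. These functions form a common core for the operators $D\pm e^{-D}-1-q$ with $q$ bounded, and convergence on a common core implies strong resolvent convergence \cite[Theorem VIII.25]{RS}. Hence, for a suitable $f\in C_c^\infty$, the Weyl solution $(G_\pi-G_0)f$ of the potential $q^\eps_y$ converges in $X_\pi+X_0$ to a nonzero multiple of $e^{i\xi(\lambda+v)z}$. The convergence also holds in $L^2(\sigma\dd z)$. Since $\partial_x\Gamma^\eps(0,y,\lambda)$ is the quotient $\int\sigma'|\psi|^2/(2\int\sigma|\psi|^2)$ for this Weyl solution, it tends to $g(\lambda+v)$. We conclude by~\eqref{eq:mono} and dominated convergence.
\end{proof}

\subsection{Transfer operators and subharmonicity}

For a locally bounded function defined almost everywhere, subharmonic means that the Laplacian is a nonnegative distribution. Such a function belongs to $H^1_{loc}$ and has a unique upper semicontinuous representative with the sub-mean value property. We write $h_\pm=\max(\pm h,0)$. Even and odd parts refer to the symmetry $\lambda\mapsto\bar\lambda$ of the strip $|\eta|<\pi$.

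\begin{prop}[Compactness and subharmonicity]\label{prop:sub}
Every sequence $\eps\to0$ has a subsequence along which $\Gamma^\eps$ converges locally uniformly on $\R^2\times(\HH\setminus\R)$. The limit $\Gamma$ is harmonic in $\lambda$. For $P,P'\in\R^2$, let $e$ and $o$ be the even and odd parts of $h=\Gamma(P,\cdot)-\Gamma(P',\cdot)$. Then $o$ is harmonic and $e_+$, $e_-$ are subharmonic in the whole strip $|\eta|<\pi$.
\end{prop}

\begin{proof}
We define three finite rank operators on $L^2(\R)$ by
\[
\TT_+,\ \TT_-,\ \TT=(\sigma'_{x/\eps})^{1/2}\,U(t/\eps,s/\eps)\,(G_\theta-G_{\theta'})\,(\sigma'_{y/\eps})^{1/2},
\]
with $(\theta,\theta')=(\pi,0)$, $(0,-\pi)$, $(\pi,-\pi)$ respectively, the resolvents being taken at time $s/\eps$. By Lemma~\ref{lem:time}, $\TT_+$ is holomorphic in $\HH\setminus\R$, and $\TT$ is holomorphic in the whole strip $|\eta|<\pi$. The logarithms of their norms are therefore subharmonic. For $0<|\eta|<\pi$, one has $\TT=\TT_++\TT_-$.

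Let $\lambda\in\HH\setminus\R$, and let $\psi\in W_+(\lambda)$, $\varphi\in W_-(\bar\lambda)$ evolve in time. We write $\|\psi\|_P=\|\psi(t/\eps)\|_{x/\eps}$. By~\eqref{eq:rankone},
\[
\|\TT_+(\lambda)\|=\frac{\|\psi\|_P\|\varphi\|_{P'}}{|J|},\qquad\|\TT_-(\bar\lambda)\|=\frac{\|\varphi\|_P\|\psi\|_{P'}}{|J|}.
\]
The number $J$ is the same at $P$ and $P'$. We eliminate $\varphi$ with~\eqref{eq:dual}, and we compare $\|\psi\|_P^2$ with $F$ through~\eqref{eq:Fx} and~\eqref{eq:cauchy}. Let $h^\eps=\Gamma^\eps(P,\cdot)-\Gamma^\eps(P',\cdot)$. Since $\Lambda\leq1+|\lambda|+C\eps^{-1/2}$ by~\eqref{eq:L2}, we obtain
\begin{equation}\label{eq:norms}
\big|\eps\log\|\TT_+(\lambda)\|+h^\eps(\lambda)\big|+\big|\eps\log\|\TT_-(\bar\lambda)\|-h^\eps(\lambda)\big|\leq C\eps\big(|\log\eps|+\big|\log|\eta|\big|\big)
\end{equation}
for non-real $\lambda$ in any compact subset of $\HH$.

\emph{Compactness.} On a closed disc in $\HH\setminus\R$, \eqref{eq:norms} shows that $-h^\eps$ is subharmonic up to a uniformly vanishing error. Exchanging $P$ and $P'$, so is $h^\eps$. The difference between $h^\eps$ and the Poisson integral of its boundary values thus tends uniformly to $0$. Taking $P'=(0,0)$ and using~\eqref{eq:holder}, a diagonal argument gives the subsequence and the harmonicity of the limit.

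\emph{Crossing the real axis.} Assume first that $e\not\equiv0$. Being even and harmonic off $\R$, the function $e$ is nonzero almost everywhere. Where $e\neq0$, the exponential rates $-h(\lambda)$ of $\|\TT_+(\lambda)\|$ and $h(\bar\lambda)$ of $\|\TT_-(\lambda)\|$ are distinct. By the triangle inequality,
\[
\eps\log\|\TT(\lambda)\|\longrightarrow\max\big(-h(\lambda),h(\bar\lambda)\big)=|e|-o\qquad\text{almost everywhere}.
\]
By~\eqref{eq:holder} and~\eqref{eq:norms}, the left-hand side has a locally integrable upper bound independent of $\eps$. By the sub-mean value property, it is locally uniformly bounded above. Such a sequence of subharmonic functions either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{loc}$ \cite[Theorem 4.1.9]{Hormander}. Hence $|e|-o$ is subharmonic.

In particular, $|e|-o$ belongs to $H^1_{loc}$, and so do its even and odd parts. The trace of $o$ on $\R$ vanishes, so $o$ is harmonic by reflection, and $|e|$ is subharmonic. Since $e$ is even and $|\nabla e|=|\nabla|e||$ almost everywhere, $e$ belongs to $H^1_{loc}$ as well. We test $\Delta|e|\geq0$ against $\chi\min(e_+/\tau,1)$, where $\tau>0$ and $0\leq\chi\in C_c^\infty$:
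\[
\int\min(e_+/\tau,1)\nabla e_+\cdot\nabla\chi\leq-\frac1\tau\int_{0<e<\tau}\chi|\nabla e|^2\leq0 .
\]
Letting $\tau\to0$ shows that $e_+$ is subharmonic, and $e_-$ is treated in the same way.

If $e\equiv0$, we only need to consider $o$. Let $P''=(s,y+1)$. By~\eqref{eq:mono}, the pairs $(P,P'')$ and $(P'',P')$ have nonzero even parts. Their odd parts are harmonic, and $o$ is their sum.
\end{proof}

\subsection{Uniqueness of the limit}

We denote by $\D(\lambda_0,r)$ the disc of center $\lambda_0$ and radius $r$. The next lemma uses a barrier which is classical for the thin obstacle problem, see \cite{ACS}.

\begin{lem}[Barrier]\label{lem:barrier}
Let $\lambda_0\in\R$, and let $w$ be a bounded function on $\D(\lambda_0,2r)$, subharmonic off $\R$, such that $w_+$ is subharmonic. Assume that $w\leq M-k|\eta|$, where $0\leq2M\leq kr$. Then $w\leq0$ almost everywhere on $\D(\lambda_0,r)$.
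\end{lem}

\begin{proof}
Let $\mu\in(\lambda_0-r,\lambda_0+r)$, $\tau>0$ and $b(\lambda)=\tau+Mr^{-2}\Re((\lambda-\mu)^2)$. Near $\R$ one has $b>0$, so that $(w-b)_+=(w_+-b)_+$ there. Hence $(w-b)_+$ is subharmonic in the whole disc. On the circle $|\lambda-\mu|=r$, one has $b=\tau+M-2M\eta^2/r^2\geq\tau+M-k|\eta|$. Thus $(w-b)_+$ vanishes near this circle, and therefore inside it. In particular $w(\mu+i\eta)\leq\tau$ for $0<|\eta|<r$, and we let $\tau\to0$.
\end{proof}

We will also use two elementary facts.

\begin{itemize}
\item[(A)] Let $h$ be continuous, and harmonic off $\R$. The following are equivalent: $|h|$ is subharmonic; $h_+$ and $h_-$ are subharmonic; $\pm h$ is subharmonic near each real point where $\pm h>0$. Indeed, the sub-mean value inequality for a nonnegative function is trivial at its zeros. The third property is preserved when one adds to $h$ a harmonic function which vanishes on $\R$.
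\item[(B)] Let $w$ be continuous on $\overline\HH$ and subharmonic in $\HH$, with polynomial growth. If $w\leq0$ on $\partial\HH$ and $w$ is bounded above on every $\Sec_\alpha$, then $w\leq0$. Indeed, the Phragm\'en-Lindel\"of principle in two thin sectors with vertex $i\pi$, adjacent to $\partial\HH$, shows that $w$ is bounded above, and the maximum principle applies.
\end{itemize}

Let $\Gamma$ be a limit as in Proposition~\ref{prop:sub}, and let $E(P)$ be the even part of $\Gamma(P,\cdot)$. By Lemma~\ref{lem:initial}, $\Gamma(0,y,\cdot)=\Gamma_y$. By~\eqref{eq:mono},
\begin{equation}\label{eq:strict}
E(s,y')-E(s,y)\geq\tfrac12(y'-y)|\eta|\qquad\text{for }y'\geq y .
\end{equation}

\begin{prop}[Limits are admissible]\label{prop:adm}
For every $P$, the function $\Gamma(P,\cdot)$ extends to an admissible exponent at $P$. For all $P,P'$, the function $|\Gamma(P,\cdot)-\Gamma(P',\cdot)|$ is subharmonic in $\HH$.
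\end{prop}

\begin{proof}
Let $\lambda_0,s\in\R$. On $\D(\lambda_0,2)$, \eqref{eq:strict} gives $E(P)-E(s,y)\leq M-y|\eta|/2$ for $y\geq0$, with $M$ independent of $y$. The same bound holds for $E(s,-y)-E(P)$. By Lemma~\ref{lem:barrier}, for $y$ large enough,
\begin{equation}\label{eq:bracket}
E(s,-y)\leq E(P)\leq E(s,y)\qquad\text{on }\D(\lambda_0,1).
\end{equation}
Take $s=0$. The functions $E(0,y)-E(P)$ and $E(P)-E(0,-y)$ are nonnegative on this disc, hence subharmonic by Proposition~\ref{prop:sub}. The sum of their upper semicontinuous representatives is the continuous function $E(0,y)-E(0,-y)$, so both are continuous. As the odd part of $\Gamma(P,\cdot)$ is harmonic, $\Gamma(P,\cdot)$ extends continuously across $\R$.

The subharmonicity of $|\Gamma(P,\cdot)-\Gamma(P',\cdot)|$ now follows from Proposition~\ref{prop:sub} and (A). The remaining conditions of Definition~\ref{def:adm} follow from~\eqref{eq:holder} with $P'=(0,0)$ and from~\eqref{eq:sector}.
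\end{proof}

\begin{prop}[Uniqueness]\label{prop:unique}
There is at most one admissible exponent at a given point.
\end{prop}

\begin{proof}
Let $\Gamma^1$ and $\Gamma^2$ be admissible at the same point, and let $\lambda_0\in\R$. The odd part of $\Gamma^j-\Gamma_y$ is harmonic by reflection. By (A), its even part has subharmonic positive and negative parts. The proof of~\eqref{eq:bracket} therefore applies, and shows that $\Gamma_{-y}(\lambda_0)\leq\Gamma^j(\lambda_0)\leq\Gamma_y(\lambda_0)$ for large $y$.

Assume that $\Gamma^1(\lambda_0)\neq\Gamma^2(\lambda_0)$. By the intermediate value theorem, there is $y$ such that $\Gamma_y(\lambda_0)$ lies strictly between these two values. Near $\lambda_0$, we then have
\[
|\Gamma^1-\Gamma^2|=|\Gamma^1-\Gamma_y|+|\Gamma^2-\Gamma_y|,
\]
which is subharmonic. By (A), $|\Gamma^1-\Gamma^2|$ is subharmonic in $\HH$, and by (B) it vanishes.
\end{proof}

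\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:char}]
Propositions~\ref{prop:sub}, \ref{prop:adm} and~\ref{prop:unique} show that there is exactly one admissible exponent $\Gamma(t,x,\cdot)$ at each point, and that the whole family $\Gamma^\eps$ converges to $\Gamma$ locally uniformly. This limit only depends on $u_0$.

We divide~\eqref{eq:trace} by $\Im e^{\xi(-i\kappa)}$, which is equivalent to $1/\kappa$. Letting $\eps\to0$ and then $\kappa\to\infty$, we find that $\int_x^{x'}u^\eps(t)$ converges, uniformly for $|t|\leq R$, and that its limit is the right-hand side of~\eqref{eq:recover}. Since $u^\eps(t)$ is bounded in $L^2(\X)$ and step functions are dense, $u^\eps(t)$ converges weakly, uniformly on compact time intervals. In particular, the limit is weakly continuous in time.
\end{proof}

\section{Multivalued solution and deep water limit}\label{sec:structure}

\subsection{Bounded initial data}

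\begin{lem}\label{lem:bounded}
Assume that $|u_0|\leq A$. There is an absolute constant $C$ such that, on $\HH$,
\begin{equation}\label{eq:lip}
|\Gamma(P,\cdot)-\Gamma(P',\cdot)-\Gf(P-P',\cdot)|\leq C\big(|x-y|+(1+A)|t-s|\big).
\end{equation}
For $x<x'$, the quotient $k=(\Gamma(t,x',\cdot)-\Gamma(t,x,\cdot))/(x'-x)$ satisfies
\begin{equation}\label{eq:kinetic}
g(\cdot+A)\leq k\leq g(\cdot-A),\qquad\frac1{x'-x}\int_x^{x'}\ZD[u_0](t)=\frac1\pi\int_\R(g-k)\dd\lambda .
\end{equation}
\end{lem}

\begin{proof}
The functions $\Gamma_y$ vanish on $[A,\infty)$ and are harmonic across $(-\infty,-A)$. The same holds for $\Gamma(P,\cdot)$ by~\eqref{eq:bracket} with $s=0$, because two subharmonic functions with harmonic sum are harmonic.

Let $h=\Gamma(P,\cdot)-\Gamma(P',\cdot)$ and
\[
h^A(\lambda)=\Im\big((x-y)\xi(\lambda-A)-(t-s)(\xi(\lambda-A)-\lambda)^2\big).
\]
The function $h^A$ is harmonic in $\HH\setminus[A,\infty)$. By~\eqref{eq:xi}, on $[-A,A]$ it is bounded by $M=C(|x-y|+(1+A)|t-s|)$. The difference $h-h^A$ vanishes on $[A,\infty)$ and on $\partial\HH$, and it is bounded on every $\Sec_\alpha$. At a point of $[-A,A)$ where $h-h^A>M$, one has $h>0$, so $h$ is subharmonic nearby. Hence $(h-h^A-M)_+$ is subharmonic in $\HH$, and it vanishes by (B). Changing signs, we get $|h-h^A|\leq M$. The same argument applies with $\Gf(P-P',\cdot)$ in place of $h$, and~\eqref{eq:lip} follows.

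The function $k$ takes values in $[0,\pi]$, so it is subharmonic by Proposition~\ref{prop:adm}. It equals $\pi$ on $\partial\HH$. The maximum principle in $\HH\setminus[-A,\infty)$ and in $\HH\setminus[A,\infty)$ gives the two inequalities in~\eqref{eq:kinetic}. On $\R$, $|g-k|$ is thus bounded by $g(\cdot-A)-g(\cdot+A)$, whose integral is $2\pi A$. The Poisson formula in the lower half-plane reads
\[
\kappa\,(g-k)(-i\kappa)=\frac1\pi\int_\R\frac{\kappa^2}{\kappa^2+\lambda^2}(g-k)(\lambda)\dd\lambda,
\]
and we conclude by~\eqref{eq:recover}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:deep}]
We use~\eqref{eq:scaling} with $N\to\infty$. Let $\Gamma^N$ and $\Gamma^N_y$ be associated with the data $Nu_0$. We fix real numbers $t,x,\mu$ and claim that
\begin{equation}\label{eq:deep}
\Gamma^N(t/N,x,N\mu)\longrightarrow\pi\int_0^{x+2t\mu}\un_{u_0(z)+\mu<0}\dd z .
\end{equation}
Let $y>x+2t\mu$ and $h=\Gamma^N(t/N,x,\cdot)-\Gamma^N_y-(x-y)\eta$. This function vanishes on $\partial\HH$. By (A), $h_+$ extended by $0$ is subharmonic in $\C$. Let $0<\rho<1$. By~\eqref{eq:lip} and~\eqref{eq:xi}, on $\D(N\mu,\rho N)\cap\HH$,
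\[
h(\lambda)=-\eta\Big(x-y-\frac{2t}N\Re(\xi(\lambda)-\lambda)\Big)+O(1).
\]
The expression in the large parentheses is bounded. When $\eta<0$, it equals $x-y+2t\mu+O(\rho)+O(N^{-1}\log N)$, which is below a negative constant for $\rho$ small and $N$ large. On the disc, $h_+$ is therefore bounded and supported in a horizontal strip of bounded width. The sub-mean value property gives $h_+(N\mu)=O(1/N)$.

Moreover $\Gamma_y^N(N\mu)\to\pi\int_0^y\un_{u_0+\mu<0}$ by dominated convergence. Letting $y$ decrease to $x+2t\mu$, we get the upper bound in~\eqref{eq:deep}. The lower bound follows in the same way from $y<x+2t\mu$ and $h_-$.

By~\eqref{eq:scaling} and~\eqref{eq:kinetic},
\[
\int_x^{x'}\ZD_\delta[u_0](t)=\frac1\pi\int_\R\big[(x'-x)g(N\mu)-\Gamma^N(t/N,x',N\mu)+\Gamma^N(t/N,x,N\mu)\big]\dd\mu .
\]
The integrand is dominated by $(x'-x)\big(g(N\mu-NA)-g(N\mu+NA)\big)$, with $A=\|u_0\|_{L^\infty}$, and this bound converges in $L^1(\R)$. By~\eqref{eq:deep}, the integral tends to
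\[
\int_x^{x'}\int_\R\big(\un_{\mu<0}-\un_{u_0(z+2t\mu)+\mu<0}\big)\dd\mu\dd z=\int_x^{x'}u^B_{alt}(t).
\]
Since $\|\ZD_\delta[u_0](t)\|_{L^2}\leq\|u_0\|_{L^2}$, the theorem follows.
\end{proof}

\subsection{Characteristics}

In this part, $u_0$ is any real function in $L^2(\X)$. The following lemma is proved with the two-dimensional monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, keeping track of the remainder.

\begin{lem}\label{lem:acf}
Let $w$ be continuous and even near $0\in\C$, harmonic off $\R$, with $w_+$ and $w_-$ subharmonic. Assume that there is $c>0$ such that $\sup_{\D(0,r)}w_\pm\geq cr$ for both signs and all small $r$. Then $r\mapsto w(ir)^2/r^3$ is integrable near $r=0^+$.
\end{lem}

\begin{proof}
Let $\En_\pm(r)=\int_{\D(0,r)}|\nabla w_\pm|^2$. By the maximum principle, $w$ takes both signs on each small circle $|\lambda|=r$. For almost every $r$, the maximum of $w_\pm^2$ on this circle is thus at most $2\pi r\En_\pm'(r)$. Using the maximum principle again and integrating, we get
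\begin{equation}\label{eq:supE}
c^2r^2\leq\sup_{\D(0,r)}w_\pm^2\leq4\pi\En_\pm(2r).
\end{equation}
Let $\theta_\pm(r)$ be the angle of the longest arc of the circle on which $\pm w>0$, so that $\theta_++\theta_-\leq2\pi$. Subharmonicity and the Wirtinger inequality on each arc give, for almost every $r$,
\[
\En_\pm(r)\leq\int_{|\lambda|=r}w_\pm\partial_rw_\pm\leq\frac{r\theta_\pm(r)}{2\pi}\En_\pm'(r).
\]
Consequently,
\begin{equation}\label{eq:acf}
r\frac{\mathrm d}{\mathrm dr}\log\frac{\En_+\En_-}{r^4}\geq\Theta(r):=\frac{2\pi}{\theta_+}+\frac{2\pi}{\theta_-}-4\geq0 .
\end{equation}
Hence $\En_+\En_-\leq Cr^4$. By~\eqref{eq:supE}, both $\En_\pm(r)$ are comparable to $r^2$, and $|w(\lambda)|\leq C|\lambda|$. Since $w$ is harmonic off $\R$, its gradient is bounded in the region $|\eta|\geq|\Re\lambda|$.

Suppose that $w$ has no zero on the circle within an angle $d\leq\pi/4$ of $ir$. As $w$ is even, it has the same sign within an angle $d$ of $-ir$. One of the angles $\theta_\pm$ is then at most $\pi-2d$, and $\Theta\geq\frac{2\pi}{\pi-2d}+\frac{2\pi}{\pi+2d}-4\geq d^2$. It follows that $w(ir)^2\leq Cr^2\Theta(r)$. The logarithm in~\eqref{eq:acf} is bounded, and integrating~\eqref{eq:acf} gives the result.
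\end{proof}

\begin{proof}[Proof of point 1 in Theorem~\ref{thm:whitham}]
Fix $\lambda\in\R$, and write $P\succeq P'$ when $E(P)\geq E(P')$ in a complex neighborhood of $\lambda$. Given $P$ and $s$, let
\[
Y^-=\sup\{y\mid P\succeq(s,y)\},\qquad Y^+=\inf\{y\mid(s,y)\succeq P\}.
\]
By~\eqref{eq:strict} and~\eqref{eq:bracket}, these two sets are half-lines, and $-\infty<Y^-\leq Y^+<\infty$.

Assume that $Y^-<y_1<y_2<y_3<y_4<Y^+$, and let $w^j=E(P)-E(s,y_j)$. Let $j\in\{2,3\}$. If $w^j\leq cr$ on $\D(\lambda,r)$, then $w^4\leq cr-\frac12(y_4-y_3)|\eta|$ on this disc. For $c$ small, independently of $r$, Lemma~\ref{lem:barrier} would give $(s,y_4)\succeq P$, which is false. The same argument with $y_1$ applies to $-w^j$. Thus $w^2$ and $w^3$ satisfy the assumptions of Lemma~\ref{lem:acf} at $\lambda$. This contradicts $w^2-w^3\geq\frac12(y_3-y_2)|\eta|$. Hence $Y^-=Y^+$, and we denote this number by $Y_s(P,\lambda)$.

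Let $y_-<Y_s(P,\lambda)<y_+$. By~\eqref{eq:strict}, there is $k>0$ such that $E(P)-E(s,y_+)\leq-k|\eta|$ and $E(s,y_-)-E(P)\leq-k|\eta|$ near $\lambda$. By~\eqref{eq:holder} and Lemma~\ref{lem:barrier}, there is $r>0$ such that
\begin{equation}\label{eq:stable}
E(s,y_-)\leq E(\widetilde P)\leq E(s,y_+)\quad\text{on }\D(\lambda,r),\text{ for all }\widetilde P\text{ close to }P .
\end{equation}
This shows that $Y_s$ is continuous in $(P,\lambda)$.

We set $Y(t,x,\lambda)=Y_0((t,x),\lambda)$ and $X(t,y,\lambda)=Y_t((0,y),\lambda)$. They are nondecreasing in $x$ and $y$, and $Y(0,x,\lambda)=x$. If $y<Y(t,x,\lambda)$, then $(t,x)\succeq(0,y)$, so $X(t,y,\lambda)\leq x$. If $y>Y(t,x,\lambda)$, then likewise $X(t,y,\lambda)\geq x$. By continuity, $X(t,Y(t,x,\lambda),\lambda)=x$. By symmetry, $X(t,\cdot,\lambda)$ and $Y(t,\cdot,\lambda)$ are inverse to each other.

The property of $Y$ in the statement follows from Proposition~\ref{prop:sub}. If two numbers had this property, then for all $y$ between them, $E(t,x)-E(0,y)$ would be even, harmonic near $\lambda$ and zero on $\R$. It would thus vanish near $\lambda$, contradicting~\eqref{eq:strict}.
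\end{proof}

Letting $y_\pm$ tend to $Y(t,x,\lambda)$ in~\eqref{eq:stable}, we note that
\begin{equation}\label{eq:foot}
\Gamma(t,x,\lambda)=\Gamma_{Y(t,x,\lambda)}(\lambda)\qquad\text{for }\lambda\in\R .
\end{equation}

\subsection{Branches and Whitham equations}

We now make the additional assumptions of Theorem~\ref{thm:whitham}, and we fix $t$. Let
\[
Z(y)=X(t,y,-u_0(y)).
\]
The solutions to~\eqref{eq:branches} are the numbers $u_0(y)$ with $Z(y)=x$. The function $Z$ is continuous. It is also proper, since $u_0$ is bounded and $y=Y(t,Z(y),-u_0(y))$.

\begin{lem}[Regularity of the multivalued solution]\label{lem:lipschitz}
The function $Z$ is Lipschitz near every point $y_0$ such that $u_0'(y_0)\neq0$.
\end{lem}

\begin{proof}
We treat the case $u_0'(y_0)<0$. The other case is obtained by reversing the orientation of $x$ and $y$ and the sign of $E$. We choose $y_-<y_0<y_+$ such that $u_0'<0$ on $[y_-,y_+]$, and we set $\lambda_0=-u_0(y_0)$. For real $\lambda$ close to $\lambda_0$, let $y(\lambda)\in(y_-,y_+)$ be defined by $u_0(y(\lambda))=-\lambda$.

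By~\eqref{eq:stable}, there are a small $r>0$ and a neighborhood $I$ of $Z(y_0)$ such that $E(0,y_-)\leq E(t,x)\leq E(0,y_+)$ on $\D(\lambda_0,4r)$ for $x\in I$. Let
\[
w_x=E(0,y_+)-E(t,x),\qquad\phi(\lambda)=\int_{y_-}^{y_+}g(\Re\lambda+u_0(z))\dd z .
\]
On this disc, the functions $w_x$ are nonnegative, subharmonic and uniformly bounded. They are therefore bounded in $H^1_{loc}$.

The function $\phi$ is $C^3$ near $\lambda_0$. Indeed, it has the form $\int g(\Re\lambda+v)\rho(v)\dd v$, where $\rho$ is bounded, compactly supported and $C^2$ near $-\lambda_0$, while $g|_\R$ is smooth away from $0$ and has an integrable derivative. For real $\lambda$ in the disc, \eqref{eq:foot} gives
\begin{equation}\label{eq:contact}
(\phi-w_x)(\lambda)=\int_{y_-}^{Y(t,x,\lambda)}g(\lambda+u_0(z))\dd z\geq0 .
\end{equation}
This is positive exactly when $Y(t,x,\lambda)>y(\lambda)$, that is, when $x>Z(y(\lambda))$. In that case, $w_x$ is harmonic near $\lambda$. To see this, take $y(\lambda)<y<Y(t,x,\lambda)$: the sum of the subharmonic functions $w_x$ and $E(t,x)-E(0,y)$ is harmonic near $\lambda$.

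For small real $\tau$ and $x,x'\in I$, we consider on $\D(\lambda_0,3r)$ the function
\[
f_{x,x'}(\lambda)=(\phi-w_x)(\lambda+\tau)-(\phi-w_{x'})(\lambda)+C_0|\tau|\eta^2,
\]
where $2C_0$ bounds the third derivative of $\phi$. It is subharmonic off $\R$. At a real point where it is positive, \eqref{eq:contact} gives $(\phi-w_x)(\lambda+\tau)>0$. Near this point, $w_x(\cdot+\tau)$ is then harmonic, and $f_{x,x'}$ is subharmonic. Hence $(f_{x,x'})_+$ is subharmonic.

The $H^1$ bound gives $\|f_{x,x}\|_{L^2}\leq C|\tau|$. By the sub-mean value property, $f_{x,x}\leq C_1|\tau|$ on $\D(\lambda_0,2r)$. Let $C_2=4C_1/r$ and $x'=x+C_2|\tau|$. By~\eqref{eq:strict},
\[
f_{x,x'}\leq|\tau|\big(C_1-\tfrac12C_2|\eta|\big)\qquad\text{on }\D(\lambda_0,2r).
\]
Lemma~\ref{lem:barrier} implies that $f_{x,x'}\leq0$ on $\D(\lambda_0,r)$. For real $\lambda$ close to $\lambda_0$, the inequality $x>Z(y(\lambda+\tau))$ therefore implies $x+C_2|\tau|>Z(y(\lambda))$. This means that $\lambda\mapsto Z(y(\lambda))$ is Lipschitz near $\lambda_0$, and the lemma follows.
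\end{proof}

\begin{proof}[Proof of points 2 and 3 in Theorem~\ref{thm:whitham}]
A Lipschitz function on a compact interval takes almost every value finitely many times. By Lemma~\ref{lem:lipschitz} and the assumption on $u_0$, almost every $x$ has the following two properties: $Z^{-1}(x)$ is locally finite in $\{u_0'\neq0\}$, and it does not meet the boundary of $\{u_0'=0\}$. The set $Z^{-1}(x)$ is compact, and $u_0$ is locally constant in the interior of $\{u_0'=0\}$. Hence $u_0(Z^{-1}(x))$ is finite, which is the first claim.

We fix such an $x$ and set $P=(t,x)$. The continuous function $b(\lambda)=\lambda+u_0(Y(t,x,\lambda))$ has finitely many zeros and tends to $\pm\infty$ at $\pm\infty$. Thus $\Sigma=\Sigma(t,x)$ has the form~\eqref{eq:bands}.

Let $\lambda\in\R$ with $b(\lambda)\neq0$. We apply~\eqref{eq:stable} with $s=0$ and $y_\pm$ close to $Y(t,x,\lambda)$. If $b(\lambda)>0$, then $\Gamma_{y_+}-\Gamma_{y_-}$ vanishes on a real neighborhood of $\lambda$, and so does $\Gamma(\widetilde P,\cdot)-\Gamma(P,\cdot)$ for all $\widetilde P$ close to $P$. If $b(\lambda)<0$, then $\Gamma_{y_+}-\Gamma_{y_-}$ is harmonic in a disc centered at $\lambda$. So is $\Gamma(\widetilde P,\cdot)-\Gamma(P,\cdot)$, because the two differences in~\eqref{eq:stable} are subharmonic.

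Consider now the difference quotients of $\Gamma$ at $P$, in the direction $x$ or $t$. By~\eqref{eq:lip}, they differ from $g$, respectively from $-\Im((\xi-\lambda)^2)$, by a uniformly bounded function. They equal $\pi$, respectively $0$, on $\partial\HH$. By compactness of bounded harmonic functions and reflection, they converge along subsequences, locally uniformly on $\overline\HH$ minus the zeros of $b$. Any limit is harmonic off $\Sigma$ and vanishes on $\Sigma$, except possibly at these finitely many points, near which it is bounded. These points are removable singularities or regular boundary points, so the limit is $g_\Sigma$, respectively $f_\Sigma$. We have proved that
\[
\partial_x\Gamma(t,x,\cdot)=g_{\Sigma(t,x)},\qquad\partial_t\Gamma(t,x,\cdot)=f_{\Sigma(t,x)}
\]
away from the zeros of $b$. If $x$ is also a Lebesgue point of $\ZD[u_0](t)$, dominated convergence in~\eqref{eq:kinetic} gives~\eqref{eq:formula}. Finally, $\Gamma(\cdot,\cdot,\lambda)$ is Lipschitz by~\eqref{eq:lip}, and~\eqref{eq:whitham} is the equality of its mixed distributional derivatives.
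\end{proof}

\end{document}
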